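\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\newtheorem*{introprop}{Proposition \ref{P:mmp}}
\newtheorem*{introthm}{Theorem \ref{T:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}[theorem]{\textbf{Question}}
\numberwithin{equation}{section}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\square$ (claim)}}{\end{proof}}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
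\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[The Maximum Modulus Principle and Good Reduction]{On the Maximum Modulus Principle and Good Reduction of Endomorphisms of Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that potential good reduction of an endomorphism of $\PP^N$, over a non-archimedean field of residue characteristic zero or sufficiently large, can be recognized on the Berkovich space. It is equivalent to the existence of a totally invariant divisorial point, to the existence of any projective model to which the map extends, and to having zero entropy and non-positive Lyapunov exponent. This extends the criteria of Rivera-Letelier and Favre--Rivera-Letelier to every dimension.

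We also show that, unlike in dimension one, the equilibrium measure can be a Dirac mass in the absence of good reduction, and that a restriction on the residue characteristic is necessary.
\end{abstract}

\maketitle

\section{Introduction}
A rational function over a non-archimedean field has potential good reduction if, in some coordinate, its degree does not drop when its coefficients are reduced. The definition is algebraic, but the property is dynamical. Rivera-Letelier showed that it amounts to the existence of a totally invariant non-classical point of the Berkovich line \cite{RL}. Favre and Rivera-Letelier showed that it holds exactly when the equilibrium measure has an atom, and exactly when the entropy vanishes \cite{FR}.

The problem of finding such a criterion on $\PP^N$, $N\geq 2$, has remained open. Good reduction is known to be equivalent to the Green function being the logarithm of the standard norm (see \cite{KS} and \cite{PST}), but this presupposes the right coordinates. Favre, Truong and Xie proved that a map which extends to some projective model has zero topological entropy, and they conjectured the converse for polarized endomorphisms \cite[Theorem B and Conjecture 1]{FTX}. We know of no converse for $N\geq 2$. On the line every divisorial point is the Gauss point of some coordinate. In higher dimension this is false, and one must first build a model out of a point.

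In \cite{Halevi}, Halevi attaches to an affine variety $V$ with a Zariski dense generically stable type $p$ the ring $K[V]^p$ of functions which are integral at $p$. Its spectrum is a model of $V$, functorial in $(V,p)$, on which a maximum modulus principle holds. The construction originates in the work of Hrushovski and Rideau-Kikuchi on groups \cite{HRK}. We use it with an endomorphism in place of the group law, and use the dynamics to show that the resulting model is of finite type and smooth.

Let $K$ be a complete algebraically closed non-trivially valued field and $f$ an endomorphism of $\PP^N_K$ given by forms of degree $d\geq 2$. Write $\mu_f$ for its equilibrium measure and $\chi(f)$ for its Lyapunov exponent, the integral of $\log|\det Df|$ against $\mu_f$. Section \ref{s:prelim} collects the definitions and the facts we need.

In Section \ref{s:mmp} we show that $\mu_f$ is a Dirac mass as soon as the entropy vanishes, and then prove:
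\begin{introprop}
If $\mu_f=\delta_p$, then the canonical norm of every homogeneous polynomial attains its maximum at $p$.
\end{introprop}

Thus Halevi's ring is the ring of polynomials bounded by $1$ on the filled Julia set. In Section \ref{s:finite} we assume that $\chi(f)\leq 0$ and that the residue characteristic is zero. We show that the atom is divisorial (Proposition \ref{P:divisorial}), pass to a family over a curve (Proposition \ref{P:transfer}), and prove that the ring is then finitely generated (Proposition \ref{P:fg}). In Section \ref{s:good} we prove that it is a polynomial ring, and obtain the following.

\begin{introthm}
There is $\ell_0=\ell_0(N,d)$ such that, if the residue characteristic of $K$ is zero or greater than $\ell_0$, the following are equivalent:
\begin{enumerate}
\item $f$ has potential good reduction;
\item $f$ extends to a self-map of some flat projective model of $\PP^N_K$;
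\item there is a divisorial point $p$ with $f^{-1}(p)=\{p\}$;
\item $\htop(f)=0$ and $\chi(f)\leq 0$;
\item $h_{\mu_f}(f)=0$ and $\chi(f)\leq 0$;
\item $\mu_f$ has an atom and $\chi(f)\leq 0$.
\end{enumerate}
\end{introthm}

For $N=1$ the condition on $\chi(f)$ is superfluous. Example \ref{E:dirac} shows that for $N=2$ it cannot be omitted from (5) or (6). Example \ref{E:wild} shows that (2) and (3) do not imply (1) when the residue characteristic equals $d$.

Condition (2) is the notion of good reduction used in \cite{FTX}. We do not prove their conjecture as stated. We prove it, with the stronger conclusion (1), for endomorphisms of $\PP^N$ over the above fields which satisfy the necessary condition $\chi(f)\leq 0$. The constant $\ell_0$ is not effective.

Several steps have precedents. Section \ref{ss:atoms} follows the complex proof of exactness of the equilibrium measure (see \cite{DS}). Proposition \ref{P:divisorial} rests on Temkin's work on K\"ahler seminorms \cite{Temkin}. Deducing finite generation from \cite{BCHM}, for a divisor of small log discrepancy, is a standard device in K-stability (see \cite{BLX}). The trace of an endomorphism is used in place of a Frobenius splitting in \cite{KT}, and total invariance of a singular locus appears in \cite{BH}. Ultralimits of degenerating maps are used in \cite{Luo} and \cite{FG}.

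\section{Preliminaries}\label{s:prelim}
Unless stated otherwise, $K$ is algebraically closed and complete for a non-trivial non-archimedean absolute value. Its valuation ring is $\cO_K$ and its residue field is $k$. Points of a variety over a complete field are points of its Berkovich analytification, and $\cH(x)$ is the completed residue field at $x$. A point is \emph{divisorial} if the residual transcendence degree of $\cH(x)$ equals the dimension of the variety.

We write $\eta_r$ for the Gauss point of $\Aff^r$, at which the coordinates have absolute value $1$ and algebraically independent residues. It is the generic type of $\cO^r$, which is definable without parameters. So for a formula $\theta(y,b)$ in the language of valued fields, the assertion $(d_{\eta_r}y)\theta(y,b)$, that $\theta$ holds for generic $y$, is first order in $b$. The theory of non-trivially valued algebraically closed fields is model complete, and it is complete once the two characteristics are fixed \cite{Robinson}.

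\subsection{The Green Function and the Equilibrium Measure}
Fix $N\geq 1$ and $d\geq 2$, and let $R=K[X_0,\dots,X_N]=\bigoplus_m R_m$. Let $f$ be an endomorphism of $\PP^N$ with a homogeneous lift $F=(F_0,\dots,F_N)$ of degree $d$. Put
\[\phi(s)=s\circ F,\qquad J=\det(\partial F_i/\partial X_j).\]
The ring $R$ is free of rank $d^{N+1}$ over $\phi(R)$. With $|x|=\max_i|X_i(x)|$, the Green function is $G=\lim_n d^{-n}\log|F^n|$. It satisfies $G\circ F=dG$, and $G-\log|\cdot|$ is a continuous function on $\PP^N$.

We say that $f$ has \emph{potential good reduction} if for some $g\in\mathrm{GL}_{N+1}(K)$ the map $g^{-1}Fg$ has coefficients in $\cO_K$ and unit resultant. Equivalently, $G(gx)=\log|x|$ for all $x$. This is a first order property of the coefficients of $F$.

For $s\in R_m$ the \emph{canonical norm} $|s|_x=|s(x)|e^{-mG(x)}$ depends only on the image of $x$ in $\PP^N$. Let $\|s\|=\sup_x|s|_x$, a supremum which may be taken over $K$-points. For general $s\in R$ let $\|s\|$ be the largest norm of a homogeneous component. Then
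\begin{equation}\label{e:bound}
\|\phi(s)\|=\|s\|,\qquad |s(x)|\leq \|s\|\max(1,e^{G(x)})^{\deg s}\quad\text{for }x\in\Aff^{N+1}.
\end{equation}

\begin{lemma}\label{L:charpoly}
Let $s\in R_m$ and let $T^D+\sum_{i\geq 1}\phi^n(a_i)T^{D-i}$ be its characteristic polynomial over $\phi^n(R)$. Each $a_i$ is zero or homogeneous of degree $im/d^n$, and
\[|a_i|_x\leq \max_{f^n(y)=x}|s|_y^{\,i},\qquad \|s\|=\max_i\|a_i\|^{1/i}.\]
\end{lemma}
\begin{proof}
Up to sign, $a_i(x)$ is the $i$-th elementary symmetric function of the values of $s$ on the geometric fibre $F^{-n}(x)$, and $G=d^{-n}G(x)$ on that fibre. The largest absolute value of a root of $T^D+\sum_i c_iT^{D-i}$ is $\max_i|c_i|^{1/i}$.
\end{proof}

For a function $u$ on $\PP^N$ let $\Lambda u(x)=d^{-N}\sum_{f(y)=x}u(y)$, counting multiplicities. Let $\cT$ be the set of functions
\[u(x)=\tfrac1m\log\max_i|s_i|_x,\]
where $m\geq 1$ and $s_1,\dots,s_l\in R_m$ have no common zero in $\PP^N$. If $u\in\cT$ then $d\Lambda u\in\cT$. Indeed, by Gauss' lemma it is the function defined by the coefficients of the norm of $\sum_iT_is_i$ over $\phi(R)[T_1,\dots,T_l]$.

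The equilibrium measure $\mu_f$ is the Monge--Amp\`ere measure of the canonical metric \cite{CL}. The following is standard.

\begin{fact}\label{F:measure}
\begin{enumerate}
\item $\mu_f$ is an $f$-invariant Radon probability measure, and $\int\Lambda u\,d\mu_f=\int u\,d\mu_f$ for continuous $u$.
\item The span of $\cT$ is dense in the space of continuous functions \cite[Theorem 7.12]{Gubler}.
\item There is a constant $C$ such that $\sup u\leq \int u\,d\mu_f+C$ for all $u\in\cT$.
\item For each divisorial $x$ there is $C_x$ such that $\sup u\leq u(x)+C_x$ for all $u\in\cT$.
\end{enumerate}
\end{fact}

Item (3) is the Chern--Levine--Nirenberg inequality (see \cite[Section 8]{BE}). Integration by parts compares $\mu_f$ with the Dirac mass at the Gauss point, where $u+G-\log|\cdot|$ is maximal. Item (4) follows in the same way, because $x$ is an atom of the Monge--Amp\`ere measure of a semipositive model metric.

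The Lyapunov exponent is $\chi(f)=\int\log|\det Df|\,d\mu_f$. As $\mu_f$ is invariant, it may be computed with any bounded metric on the canonical bundle. Let $\Omega$ be the contraction of $dX_0\wedge\dots\wedge dX_N$ with the Euler vector field. If $|d|=1$ then $F^*\Omega=d^{-1}J\,\Omega$, and therefore
\begin{equation}\label{e:chi}
\chi(f)=\int\log|J|_x\,d\mu_f(x).
\end{equation}

\subsection{Volume Forms at Divisorial Points}
Let $E$ be a complete field which is algebraically closed or has residue characteristic zero. Let $x$ be a divisorial point of a smooth $n$-dimensional variety over $E$. Choose rational functions $g_1,\dots,g_n$, of absolute value $1$ at $x$, whose residues form a separating transcendence basis. Then $\cH(x)$ is a tame extension of the completion of $E(g_1,\dots,g_n)$; in positive residue characteristic this uses the stability theorem \cite[5.3.2]{BGR}. Hence $|\partial h/\partial g_i|\leq|h|$ at $x$ for every rational function $h$.

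For a rational form $\alpha=h\,dg_1\wedge\dots\wedge dg_n$ set $\nu_x(\alpha)=|h(x)|$. The bound on derivatives shows that this does not depend on the $g_i$, and that
\begin{equation}\label{e:nu}
\nu_x(dh_1\wedge\dots\wedge dh_n)\leq|h_1(x)\cdots h_n(x)|
\end{equation}
for all rational functions $h_i$. In residue characteristic zero $\nu$ is unchanged by algebraic base change, and $\nu_y(\pi^*\alpha)=\nu_{\pi(y)}(\alpha)$ for a finite surjective map $\pi$.

Suppose that $x$ is given by a component $D$, of multiplicity $b$, of the special fibre of a regular model over the local ring of a complex curve. Let $t$ be a uniformizer of that ring, with $|t|=e^{-1}$. Since $dt\wedge dg_1\wedge\dots\wedge dg_n$ vanishes to order $b-1$ along $D$, the order of $\alpha$ as a section of the relative canonical bundle is
\begin{equation}\label{e:ord}
\ord_D\alpha=-b\log\nu_x(\alpha)+b-1.
\end{equation}

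\begin{fact}\cite[Section 8]{Temkin}\label{F:temkin}
Assume that $E$ has residue characteristic zero. Let $\alpha$ be a nowhere vanishing top form on a compact quasi-smooth strictly $E$-analytic space. The K\"ahler seminorm of $\alpha$ is an upper semicontinuous function which equals $\nu_x(\alpha)$ at divisorial points. The locus where it is maximal is a compact piecewise linear subspace, and in particular consists of Abhyankar points.
\end{fact}

\begin{lemma}\label{L:chi}
If $f$ extends to a self-map of a flat projective model, or if $\mu_f=\delta_p$ with $p$ divisorial, then $\chi(f)\leq 0$.
\end{lemma}
\begin{proof}
For a model $\mathfrak X$, the image of $\Omega^N_{\mathfrak X/\cO_K}$ defines a bounded metric on the canonical bundle of $\PP^N_K$. Pulling back by the extension of $f$ preserves this sheaf, so $|\det Df|\leq 1$ for that metric.

In the second case $f(p)=p$. Hence $\chi(f)=\log\nu_p(f^*\alpha)$ for $\alpha=dg_1\wedge\dots\wedge dg_N$ as above, and this is at most $0$ by \eqref{e:nu}.
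\end{proof}

\section{The Maximum Modulus Principle}\label{s:mmp}
In this section the residue characteristic is arbitrary.

\subsection{Atoms and Entropy}\label{ss:atoms}

\begin{lemma}\label{L:equi}
For continuous $u$, the functions $\Lambda^nu$ converge to the constant $\int u\,d\mu_f$ in $L^1(\mu_f)$ and at every divisorial point.
\end{lemma}
\begin{proof}
By density we may assume that $u\in\cT$. Let $c=\int u\,d\mu_f$. Since $d^n\Lambda^nu\in\cT$ and $\int\Lambda^nu\,d\mu_f=c$, Fact \ref{F:measure} gives
\[c\leq\sup\Lambda^nu\leq c+Cd^{-n}.\]
Thus $\int|\Lambda^nu-c|\,d\mu_f\leq 2Cd^{-n}$, and $|\Lambda^nu(x)-c|\leq (C+C_x)d^{-n}$ for divisorial $x$.
\end{proof}

\begin{proposition}\label{P:dirac}
The following are equivalent: $h_{\mu_f}(f)=0$; $\mu_f$ has an atom; $\mu_f=\delta_p$ for a point $p$ with $f^{-1}(p)=\{p\}$.

They hold if $\htop(f)=0$. They also hold if $f^{-1}(\Xi)\subseteq\Xi$ for some finite non-empty set $\Xi$ of divisorial points, and then $p\in\Xi$.
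\end{proposition}
\begin{proof}
Since $\Lambda(u\cdot (u'\circ f))=\Lambda u\cdot u'$, the operator $\Lambda$ is adjoint to composition with $f$. So it extends to a contraction of $L^1(\mu_f)$, and $\Lambda^nu\to\int u\,d\mu_f$ for every $u\in L^1(\mu_f)$. Moreover $(\Lambda^nu)\circ f^n$ is the conditional expectation of $u$ with respect to $f^{-n}\mathcal B$, where $\mathcal B$ is the Borel $\sigma$-algebra.

If the entropy of $\mu_f$ vanishes, then $f^{-1}\mathcal B=\mathcal B$ modulo null sets \cite[Corollary 4.14.3]{Walters}. So $u=(\Lambda^nu)\circ f^n$ almost everywhere. Letting $n\to\infty$, every continuous function is almost everywhere constant, and $\mu_f$ is a Dirac mass.

If $x$ is an atom and $u$ is its indicator function, then $\Lambda^nu$ vanishes off $f^n(x)$ and tends to a positive constant. So the mass of $f^n(x)$ tends to $1$, and again $\mu_f$ is a Dirac mass.

If $\mu_f=\delta_p$, the entropy is zero. Also $\Lambda u(p)=u(p)$ for all continuous $u$, which means that $f^{-1}(p)=\{p\}$.

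Finally, $h_{\mu_f}(f)\leq\htop(f)$ by the variational principle (see \cite[Section 1.2]{FTX}), and Lemma \ref{L:equi}, applied at a point of $\Xi$, shows that $\mu_f$ is supported on $\Xi$.
\end{proof}

\subsection{The Model Attached to the Atom}

\begin{proposition}\label{P:mmp}
If $\mu_f=\delta_p$, then $\|s\|=|s|_p$ for every homogeneous $s\in R$.
\end{proposition}
\begin{proof}
Let $a\in R_m$ with $m\geq 1$. Apply Fact \ref{F:measure}(3) to the function defined by $a,cX_0^m,\dots,cX_N^m$ and let $c\to 0$. This gives $\|a\|\leq e^{Cm}|a|_p$.

Now let $s\in R_m$ and let the $a_i$ be as in Lemma \ref{L:charpoly}. Since $p$ is its own only preimage, $|a_i|_p\leq|s|_p^{\,i}$. Therefore
\[\|s\|=\max_i\|a_i\|^{1/i}\leq e^{Cm/d^n}\max_i|a_i|_p^{1/i}\leq e^{Cm/d^n}|s|_p.\]
Let $n\to\infty$.
\end{proof}

\begin{definition}
We say that $F$ has the \emph{maximum modulus principle} (the mmp) if $\|\cdot\|$ is multiplicative on $R$. This norm is then a point $\bp$ of $\Aff^{N+1}$, and we set
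\[\cR=K[\Aff^{N+1}]^{\bp}=\{s\in R:\|s\|\leq 1\},\qquad \bar R=\cR/\{s:\|s\|<1\}.\]
\end{definition}

By Gauss' lemma it is enough to check multiplicativity on homogeneous elements. So if $\mu_f$ has an atom, then $F$ has the mmp. If moreover $|d|=1$, then $\chi(f)=\log\|J\|$ by \eqref{e:chi}.

\begin{lemma}\label{L:model}
Assume that $F$ has the mmp. Then $\bar R$ is a graded domain, $\phi$ induces injective endomorphisms of $\cR$ and $\bar R$, and $\cR$ is integral over $\phi(\cR)$. If $\|R\|=|K|$, then $F^{-1}(\bp)=\{\bp\}$.
\end{lemma}
\begin{proof}
The first assertions follow from \eqref{e:bound} and Lemma \ref{L:charpoly}, as does $F(\bp)=\bp$. Suppose that $F(y)=\bp$. By integrality $|s(y)|\leq 1$ for $s\in\cR$. The condition $|s(y)|<1$ defines a prime ideal of $\bar R$ which meets $\phi(\bar R)$ in $0$. As $\bar R$ is a domain integral over $\phi(\bar R)$, this ideal is zero. Hence $y=\bp$.
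\end{proof}

\section{Finiteness Properties of the Model}\label{s:finite}

\subsection{The Atom is Divisorial}\label{ss:div}
In this subsection and the next we assume:
\begin{equation}\label{e:hyp}
\operatorname{char}k=0,\qquad |K^\times|=\RR_{>0},\qquad F\text{ has the mmp},\qquad \|J\|\leq 1.
\end{equation}
The residue field of $\cH(\bp)$ is then the fraction field of $\bar R$.

Let $s=(s_1,\dots,s_r)$ be a tuple in $\cR$ which lifts a transcendence basis of $\bar R$ over $k$. Then so does $\phi(s)$. For each $j$ choose $P_j(Z,T)\in\cO_K[Z_1,\dots,Z_r,T]$, whose leading coefficient $c_j(Z)$ in $T$ has non-zero reduction, such that $\|P_j(s,\phi(s_j))\|<1$. Let $\theta(x)$ be the formula
\[\bigwedge_{j}\Big(|s_j(x)|\leq 1\ \wedge\ |c_j(s(x))|=1\ \wedge\ |P_j(s(x),s_j(F(x)))|<1\Big).\]
It holds at $\bp$. It forces the residues of the $s_j(F(x))$ to be algebraic over those of $s(x)$. Consequently
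\begin{equation}\label{e:theta}
\theta(x)\ \text{ and }\ s(F(x))=\eta_r\quad\Longrightarrow\quad s(x)=\eta_r.
\end{equation}

\begin{proposition}\label{P:divisorial}
Under \eqref{e:hyp}, the point $\bp$ is divisorial.
\end{proposition}
\begin{proof}
\setcounter{claim}{0}
Assume that $r\leq N$. Let $Y(s)=s^{-1}(\eta_r)\subseteq\Aff^{N+1}$. For $\varepsilon>0$ let $Y_\varepsilon(s)=Y(s)\cap\{G\leq\varepsilon\}$. Since $G(\bp)=0$, this is a compact neighbourhood of $\bp$ in $Y(s)$.

\begin{claim}\label{C:const}
For each non-zero $b\in R$ there is $\varepsilon>0$ such that $|b|=\|b\|$ on $Y_\varepsilon(s)$. In particular $\bigcap_\varepsilon Y_\varepsilon(s)=\{\bp\}$.
\end{claim}
\begin{claimproof}
We may assume that $\|b\|=1$. Choose $Q=\sum_{i=0}^nq_i(Z)T^i$ over $\cO_K$, with $q_0$ and $q_n$ of non-zero reduction, such that $\|Q(s,b)\|<1$. By \eqref{e:bound}, $|Q(s,b)|<1$ on $\{G\leq\varepsilon\}$ for small $\varepsilon$. On $Y(s)$ we have $|q_i(s)|\leq 1$, with equality for $i=0$ and $i=n$. This excludes both $|b|<1$ and $|b|>1$.
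\end{claimproof}

\begin{claim}\label{C:back}
For all small $\varepsilon$, $F^{-1}(Y_\varepsilon(s))\subseteq Y_{\varepsilon/d}(s)$.
\end{claim}
\begin{claimproof}
The left side is $Y_{\varepsilon/d}(\phi(s))$. By Claim \ref{C:const} for the tuple $\phi(s)$, and by \eqref{e:bound}, the formula $\theta$ holds on this set when $\varepsilon$ is small. Now use \eqref{e:theta}.
\end{claimproof}

Fix $\varepsilon$ such that Claim \ref{C:back} applies to all $\varepsilon'\leq\varepsilon$ and $|J|=\|J\|\leq 1$ on $Y_\varepsilon(s)$. By generic smoothness, $Y(s)$ is a smooth variety of dimension $N+1-r>0$ over $E=\cH(\eta_r)$. Let $\omega=dX_0\wedge\dots\wedge dX_N$, and let $\omega'$ be the nowhere vanishing top form on $Y(s)$ given by $\omega=ds_1\wedge\dots\wedge ds_r\wedge\omega'$. A point $x\in Y(s)$ is divisorial over $E$ exactly when it is divisorial in $\Aff^{N+1}$. In that case $\nu_x(\omega')=\nu_x(\omega)$, as one sees by including $s_1,\dots,s_r$ among the functions $g_i$.

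Let $W\subseteq Y_\varepsilon(s)$ be an affinoid neighbourhood of $\bp$ in $Y(s)$, and let $\Sigma\subseteq W$ be the locus where the K\"ahler seminorm of $\omega'$ is maximal. By Fact \ref{F:temkin}, and since $|E^\times|=\RR_{>0}$, it is a non-empty compact set of divisorial points.

Choose $y_0\in\Sigma$ and points $y_n$ with $F(y_{n+1})=y_n$. They are divisorial and $y_n\in Y_{\varepsilon/d^n}(s)$, so $y_n\to\bp$. Since $F^*\omega=J\omega$,
\[\nu_{y_n}(\omega)=|J(y_{n+1})|\,\nu_{y_{n+1}}(\omega)\leq\nu_{y_{n+1}}(\omega).\]
Hence $y_n\in\Sigma$ as soon as $y_n\in W$. It follows that $\bp\in\Sigma$. So $\bp$ is divisorial, contrary to $r\leq N$.
\end{proof}

\subsection{Passing to a Family over a Curve}
Let $K_0$ be an algebraic closure of $\CC(t)$, with an extension of the $t$-adic absolute value.

\begin{proposition}\label{P:transfer}
Assume \eqref{e:hyp}, and that $f$ does not have potential good reduction. Then there is an endomorphism of $\PP^N$ of degree $d$ over $K_0$, without potential good reduction, whose equilibrium measure over the completion of $K_0$ is a Dirac mass at a divisorial point.
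\end{proposition}
\begin{proof}
By Proposition \ref{P:divisorial} we have $r=N+1$ in Section \ref{ss:div}. As $\bar R$ is graded, we may take the $s_j$ homogeneous of the same degree. The fibre $s^{-1}(\eta_r)$ is a finite set of valuations. By weak approximation there are $b,b'\in R$ such that the formula $\rho(x)$ saying $|b(x)|<|b'(x)|$ holds at $\bp$ and at no other point of this fibre. Since $F^{-1}(\bp)=\{\bp\}$, we have
\begin{gather*}
(d_{\eta_r}y)\ \exists x\ \big(s(x)=y\wedge\rho(x)\big),\\
(d_{\eta_r}y)\ \forall x\ \big(s(F(x))=y\wedge\rho(F(x))\ \to\ \theta(x)\wedge\rho(x)\big).
\end{gather*}
Add the conditions that the $P_j$ have integral coefficients, that the resultant of $F$ is non-zero, and that $F$ does not have potential good reduction. All of this is a first order condition on the coefficients of $F,s,b,b'$ and the $P_j$. By completeness, it is satisfied by polynomials of the same shapes over $K_0$.

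For these new polynomials let $\Xi'=\{x: s(x)=\eta_r\wedge\rho(x)\}$. By the first formula, $s$ is dominant and $\Xi'$ is finite and non-empty. By the second formula and \eqref{e:theta}, $F^{-1}(\Xi')\subseteq\Xi'$.

The image $\Xi$ of $\Xi'$ in $\PP^N$ consists of divisorial points, as witnessed by the ratios $s_j/s_1$. Since $F$ maps the line above a point $y$ onto the line above $f(y)$, we have $f^{-1}(\Xi)\subseteq\Xi$. Apply Proposition \ref{P:dirac}.
\end{proof}

\subsection{Finite Generation}\label{ss:fg}
Here and in Section \ref{ss:smooth}, $K$ is the completion of $K_0$, the map $F$ is defined over $K_0$, and $\mu_f=\delta_p$ with $p$ divisorial.

Let $L\subseteq K_0$ be a finite extension of $\CC(t)$ over which $F$ is defined. The restriction of $p$ to $L(\PP^N)$ is a divisorial valuation, hence discrete, and $\|X_0\|^{1-d}=|(F_0/X_0^d)(p)|$. So the norms of the non-zero polynomials over $L$ generate a group in which $|L^\times|$ has finite index. By Abhyankar's lemma, we may enlarge $L$ so that this index is one.

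Let $\cO$ be the valuation ring of $L$, which is the local ring of a complex curve. We now let $t$ denote a uniformizer of $\cO$, and normalize $|t|=e^{-1}$. We also let $R=L[X_0,\dots,X_N]$ and $\cR=\{s\in R:\|s\|\leq 1\}$. Thus $\cR$ is a normal graded domain, integral over $\phi(\cR)$, the ring $\cR/t\cR$ is a domain, and each $\cR_m$ is a lattice in $R_m$.

For a divisorial point $x$ of $\PP^N_K$ and a non-zero $w\in R_{N+1}$, set
\[a(x)=\log\nu_x(\Omega/w)+\log|w|_x.\]
This does not depend on $w$, and $a(p)$ is an integer.

\begin{lemma}\label{L:a}
We have $\|J\|=1$, and $a(x)\leq a(p)$ for every divisorial $x$.
\end{lemma}
\begin{proof}
From $F^*\Omega=d^{-1}J\Omega$ we get $a(f(y))=a(y)+\log|J|_y$. Taking $y=p$ gives $|J|_p=1$. By Proposition \ref{P:mmp}, $\|J\|=1$, and so $a(f(y))\leq a(y)$ for all divisorial $y$.

Write $\Omega/w=h\,dg_1\wedge\dots\wedge dg_N$, with the $g_i$ chosen as in the definition of $\nu_p$. By \eqref{e:nu},
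\[a(y)\leq\log|(hg_1\cdots g_N)(y)|+\log|w|_y.\]
The right side is continuous at $p$, where it equals $a(p)$. By Lemma \ref{L:equi}, every neighbourhood of $p$ contains an iterated preimage $y$ of $x$, and $a(x)\leq a(y)$. The result follows.
\end{proof}

\begin{fact}\cite[Theorem 1.2]{BCHM}\label{F:bchm}
Let $\pi:\cY\to B$ be a projective morphism of complex quasi-projective varieties. Let $(\cY,\Delta)$ be a klt pair, with $\Delta$ a $\mathbb Q$-divisor, such that $K_\cY+\Delta$ is big over $B$. Then $\bigoplus_n\pi_*\cO_\cY(\lfloor n(K_\cY+\Delta)\rfloor)$ is a finitely generated $\cO_B$-algebra.
\end{fact}

\begin{proposition}\label{P:fg}
$\cR$ is a finitely generated $\cO$-algebra.
\end{proposition}
\begin{proof}
Fix $c$ with $t^cX_i\in\cR$ for all $i$. Then $\phi^j(t^cX_i)\in\cR_{d^j}$, and $\max_i\log|\phi^j(t^cX_i)|_x$ is bounded independently of $j$ and $x$. So for a large power $M>N+2$ of $d$, the function
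\[\beta(x)=-\frac1M\max_{h\in\cR_M}\log|h|_x\]
satisfies $0\leq\beta\leq\frac1{4(N+2)}$. Also $\beta(p)=0$.

Choose a regular projective model $\cY$ of $\PP^N_L$ over $\cO$ with the following properties. Its special fibre $\cY_0=\sum_{i\geq 0}b_iD_i$ has simple normal crossings, $D_0$ corresponds to $p$, and $\cR_M$ defines a morphism on $\cY$. Note that $b_0=1$. Let $y_i$ be a divisorial point of $\PP^N_K$ corresponding to $D_i$, with $y_0=p$.

Let $h$ be a general $\CC$-linear combination of a basis of $\cR_M$, and let $H\subseteq\cY$ be the corresponding member of the base point free linear system. By Bertini's theorem $H+\sum_iD_i$ has simple normal crossings, and $\frac1M\log|h|_{y_i}=-\beta(y_i)$ for all $i$. Put $\epsilon_0=\frac12$, $\epsilon_i=\frac14$ for $i>0$, and
\[\Delta=\frac{N+2}{M}H+\sum_i(1-\epsilon_i)D_i,\qquad \Gamma=K_{\cY/\cO}+\Delta+\big(a(p)-\tfrac12\big)\cY_0.\]
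The pair $(\cY,\Delta)$ is klt, and $\Gamma$ restricts to $\cO(1)$ on the generic fibre. The divisor $\cY_0$ is principal. After spreading out over the curve, Fact \ref{F:bchm} shows that $\bigoplus_{4M\mid n}H^0(\cY,n\Gamma)$ is finitely generated.

Let $4M\mid n$. On the generic fibre, the sections of $n\Gamma$ are the pluricanonical forms
\[\sigma_s=s\,\Omega^{\otimes n}/h^{n(N+2)/M},\qquad s\in R_n.\]
By \eqref{e:ord}, $\sigma_s$ is regular along $D_i$ as a section of $n\Gamma$ if and only if $\frac1n\log\nu_{y_i}(\sigma_s)\leq a(p)+\frac12-\epsilon_i/b_i$. That is,
\[\frac1n\log|s|_{y_i}+a(y_i)+(N+2)\beta(y_i)\leq a(p)+\frac12-\frac{\epsilon_i}{b_i}.\]
For $i=0$ this says that $|s|_p\leq 1$. If that holds, then for $i>0$ the left side is at most $a(p)+\frac14$, by the maximum modulus principle and Lemma \ref{L:a}. So the other inequalities hold as well.

Hence $H^0(\cY,n\Gamma)=\cR_n$, compatibly with products, and a Veronese subring of $\cR$ is finitely generated. The domain $\cR$ is integral over that subring and lies in a finite extension of its fraction field. As $\cO$ is excellent, $\cR$ is finite over it.
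\end{proof}

\section{Good Reduction}\label{s:good}

\subsection{The Model is an Affine Space}\label{ss:smooth}
We keep the setting of Section \ref{ss:fg}. Now $F$ is a finite endomorphism of the normal scheme $\Spec\cR$, and in this subsection points are points of that scheme.

\begin{proposition}\label{P:polynomial}
$\cR$ is the symmetric algebra of $\cR_1$. In particular, $f$ has potential good reduction.
\end{proposition}
\begin{proof}
\setcounter{claim}{0}
Consider the homogeneous ideal
\[I=\{\delta(t):\delta\in\operatorname{Der}_\CC(\cR)\},\]
whose formation commutes with localization. We will show that $I=\cR$.

Since $\cR$ is finitely generated, every $\CC$-derivation of $R$ preserves $\cR$ after multiplication by a power of $t$. So $I$ contains a power of $t$. Also $I\not\subseteq t\cR$, because $\Spec\cR$ is smooth over $\cO$ at the generic point of the special fibre. Thus the zero set $V$ of $I$ is a proper closed subset of the special fibre.

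Let $\Tr$ be the trace for the extension of fraction fields given by $\phi(R)\subseteq R$. Define $\tau$ by $\phi(\tau(g))=\Tr(g/J)$. This is the trace map on top forms, so $\tau(R)\subseteq R$. It satisfies
\[\tau(\phi(b)g)=b\,\tau(g),\qquad \tau(J)=d^{N+1}.\]
As in Lemma \ref{L:model}, $\|\cdot\|$ is the only extension of its restriction to $\phi(R)$. Hence $\|\tau(g)\|\leq\|g\|/\|J\|$, and $\tau(\cR)\subseteq\cR$ by Lemma \ref{L:a}. If $\delta$ is a derivation of $\cR$, then so is $\tau\circ\delta\circ\phi$, and it sends $t$ to $\tau(\delta(t))$. Therefore
\begin{equation}\label{e:compatible}
\tau(I)\subseteq I.
\end{equation}

\begin{claim}
$F^{-1}(V)=V$.
\end{claim}
\begin{claimproof}
Let $y\notin V$ be a closed point of the special fibre. Choose $g\in I$ with $g(y)=1$ which vanishes at the other points of $F^{-1}(F(y))$. Since $\cR$ is normal, the characteristic polynomial of $g$ has coefficients in $\phi(\cR)$, and its roots at $F(y)$ are the values of $g$ on this fibre. So the value of $\tau(Jg)$ at $F(y)$ is a positive integer. By \eqref{e:compatible}, $F(y)\notin V$.

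Thus $F^{-1}(V)\subseteq V$. The chain of closed sets $F^{-n}(V)$ stabilizes and $F$ is surjective, so equality holds.
\end{claimproof}

Assume that $V\neq\emptyset$. The map $F$ permutes the components of $V$. Replacing it by an iterate, which does not change $\cR$, we may assume that it fixes each of them. Let $\fz$ be a minimal prime of $I$. Then $F^{-1}(\fz)=\{\fz\}$. The Jacobian of $F^n$ is $J_n=\prod_{j<n}\phi^j(J)$.

\begin{claim}
$J\in\fz$.
\end{claim}
\begin{claimproof}
Let $\kappa$ be the residue field at $\fz$ and $\sigma$ the endomorphism of $\kappa$ induced by $\phi$. The graded domain $\cR/\fz$ has dimension $e\leq N$, and $\phi$ multiplies degrees by $d$. Comparing Hilbert series gives $[\kappa:\sigma(\kappa)]=d^e$. If $\phi$ were unramified at $\fz$, then by Nakayama's lemma $\cR_\fz$ would be generated by $d^e$ elements over $\phi(\cR_\fz)$. Its rank is $d^{N+1}$, so $\phi$ is ramified at $\fz$.

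Let $\kappa'$ be the direct limit of $\kappa$ under $\sigma$, so that $\sigma$ extends to an automorphism of $\kappa'$. The map $\cR\to\kappa'$ defines a maximal ideal $\mathfrak n$ of $\cR\otimes_\CC\kappa'$, which is preserved by $\psi=\phi\otimes\sigma$. Let $B$ be the completion at $\mathfrak n$. It is a normal domain of dimension $N+2$ containing $\kappa'[[t]]$.

Apply Fitting's lemma to the semilinear map $\psi$ on each $B/\mathfrak n^jB$ and pass to the limit. We get
\[B=B_0\oplus\mathfrak a,\qquad \mathfrak a=\{g\in B:\psi^n(g)\to 0\},\]
where $\mathfrak a$ is an ideal and $B_0\supseteq\kappa'[[t]]$ is a closed subring on which $\psi$ is bijective. Since $\phi$ is ramified at $\fz$, we have $\mathfrak a\neq 0$. So $B_0\cong B/\mathfrak a$ is a complete local domain of dimension at most $N+1$. It is therefore finite over a subring $\kappa'[[t,w_1,\dots,w_q]]$ with $q\leq N$.

Choose $c$ such that the elements $t^cX_i$ lie in $\cR$ and the derivations $\delta_j=t^c\partial/\partial X_j$ preserve $\cR$. Extend the $\delta_j$ to continuous $\kappa'[[t]]$-linear derivations of $B$. As the characteristic is zero, for $g\in B_0$ the vector $(\delta_jg)_j$ lies in the span, over the fraction field of $B$, of the $q$ vectors $(\delta_jw_i)_j$. Hence $\det(\delta_jg_i)=0$ whenever $g_0,\dots,g_N\in B_0$.

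Write $t^cX_i=g_i+g_i'$ with $g_i\in B_0$ and $g_i'\in\mathfrak a$. Then
\[t^{2c(N+1)}J_n=\det\big(\delta_j\psi^n(g_i)+\delta_j\psi^n(g'_i)\big)\longrightarrow 0.\]
If $J\notin\fz$, then every $J_n$ is a unit of $B$, and this is impossible.
\end{claimproof}

It follows that $J_n\in\fz^n$, and so $J_n\in I\cR_\fz$ for large $n$. As $\fz$ is the only prime above $\fz$, there is $b\notin\fz$ with $\phi^n(b)J_n\in I$. By \eqref{e:compatible},
\[d^{n(N+1)}b=\tau^n(\phi^n(b)J_n)\in I\subseteq\fz,\]
a contradiction. Thus $I=\cR$.

Taking a homogeneous component, we obtain a degree preserving derivation $\delta$ of $\cR$ with $\delta(t)=1$. It acts on the finite dimensional $\CC$-vector space $\cR_m/\operatorname{Sym}^m\cR_1$, where it satisfies $\delta t-t\delta=1$. Taking traces shows that this space is zero. So $\cR=\cO[Y_0,\dots,Y_N]$ for a basis $Y_i$ of $\cR_1$. As $\phi$ is a finite endomorphism of this ring, $F$ has integral coefficients and unit resultant in the coordinates $Y_i$.
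\end{proof}

Together with Proposition \ref{P:transfer}, this gives:

\begin{corollary}\label{C:zero}
Over any field, \eqref{e:hyp} implies that $f$ has potential good reduction.
\end{corollary}

\subsection{The Criterion}
Let $(K_i)_{i\in\mathbb N}$ be fields as in Section \ref{s:prelim}, and fix a non-principal ultrafilter on $\mathbb N$. The \emph{ultralimit} $K_\infty$ is the ring of bounded sequences modulo those whose absolute value tends to $0$ along the ultrafilter. It is a complete algebraically closed field with $|K_\infty^\times|=\RR_{>0}$.

\begin{lemma}\label{L:ultra}
Let $F^{(i)}$ be lifts of endomorphisms of $\PP^N$ of degree $d$ over $K_i$, whose Green functions satisfy $|G_i-\log|\cdot||\leq 2$. Then $F^{(\infty)}=\lim F^{(i)}$ is a lift of an endomorphism over $K_\infty$, and
\[G_\infty(\lim x_i)=\lim G_i(x_i),\qquad \|\lim s_i\|=\lim\|s_i\|,\]
for bounded sequences of vectors $x_i$ with non-zero limit and of forms $s_i$ of a fixed degree.
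\end{lemma}
\begin{proof}
For all $n$ we have $|\log|(F^{(i)})^n(x)|-d^nG_i(x)|\leq 2$. The case $n=1$ bounds the coefficients of $F^{(i)}$ and shows that $F^{(\infty)}$ vanishes only at $0$. The general case gives the formula for $G_\infty$. The formula for the norms follows by taking suprema over vectors with $|x|=1$.
\end{proof}

\begin{theorem}\label{T:main}
For all $N\geq 1$ and $d\geq 2$ there is $\ell_0$ with the following property. If the residue characteristic of $K$ is zero or greater than $\ell_0$, then for an endomorphism $f$ of $\PP^N_K$ of degree $d$ the following are equivalent:
\begin{enumerate}
\item $f$ has potential good reduction;
\item $f$ extends to a self-map of some flat projective model of $\PP^N_K$;
\item there is a divisorial point $p$ with $f^{-1}(p)=\{p\}$;
\item $\htop(f)=0$ and $\chi(f)\leq 0$;
\item $h_{\mu_f}(f)=0$ and $\chi(f)\leq 0$;
\item $\mu_f$ has an atom and $\chi(f)\leq 0$.
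\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\implies(2),(3)$. Take the standard model and its Gauss point.

$(2)\implies(4)$. The entropy vanishes by \cite[Theorem B]{FTX}, and $\chi(f)\leq 0$ by Lemma \ref{L:chi}.

$(4)\implies(5)\implies(6)$ and $(3)\implies(6)$. These follow from Proposition \ref{P:dirac} and Lemma \ref{L:chi}.

$(6)\implies(1)$. Put
\[\Delta(F)=\inf_{g\in\mathrm{GL}_{N+1}(K)}\ \sup_{x\neq 0}\big|G(gx)-\log|x|\big|.\]
Suppose first that $\Delta(F)=0$, and let $(g_i)$ be a minimizing sequence. The $g_i$ and their inverses are bounded. Let $g$ be their limit over the ultralimit $K_\infty$ of the constant sequence $K$. By Lemma \ref{L:ultra}, the Green function of $g^{-1}Fg$ is $\log|\cdot|$. So $f$ has potential good reduction over $K_\infty$, and hence over $K$ by model completeness.

Now assume that no $\ell_0$ works. For each $i$ there is then a map $F^{(i)}$ which satisfies (6) and has $\Delta(F^{(i)})>0$, over a field $K_i$ of residue characteristic zero or greater than $\max(i,d)$. By Proposition \ref{P:mmp} and \eqref{e:chi}, it has the mmp and its Jacobian has norm at most $1$. These two properties survive linear conjugation, and also raising the absolute value to a positive power. So we may arrange that $\Delta(F^{(i)})=1$ and $|G_i-\log|\cdot||\leq 2$.

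The ultralimit has residue characteristic zero, and by Lemma \ref{L:ultra} the map $F^{(\infty)}$ satisfies \eqref{e:hyp}. By Corollary \ref{C:zero} there is $g=\lim g_i$ with $G_\infty(gx)=\log|x|$ for all $x$. By Lemma \ref{L:ultra} again, $\sup_{|x|=1}|G_i(g_ix)|$ tends to $0$ along the ultrafilter. This contradicts $\Delta(F^{(i)})=1$.
\end{proof}

\begin{remark}
Take $\ell_0\geq d$. When the conditions hold, the reduced map is separable, so in fact $\chi(f)=0$.
\end{remark}

Petsche, Szpiro and Tepper proved that over the function field of a curve, an endomorphism of $\PP^N$ with potential good reduction at every place is isotrivial \cite{PST}. Hence:

\begin{corollary}
Let $f$ be an endomorphism of $\PP^N$ of degree at least $2$ over the function field of a smooth projective complex curve. If one of the conditions of Theorem \ref{T:main} holds at each place, then $f$ is isotrivial.
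\end{corollary}

\subsection{Examples}
Both examples use the residue field of an invariant point.

\begin{example}\label{E:dirac}
Let $\operatorname{char}k=0$ and $|\lambda|>1$, and let $f$ be the endomorphism of $\PP^2$ given by
\[f(z,w)=(z^2+1,\ w^2+\lambda z).\]
We show that $\mu_f$ is a Dirac mass and that $\chi(f)=\frac12\log|\lambda|>0$. By Lemma \ref{L:chi}, $f$ then extends to no model.

Let $n\geq 1$ and $y\in f^{-n}(\eta_2)$, and write $(z_j,w_j)=f^j(z,w)$. At $y$ all the $z_j$ have absolute value $1$, with residues $\bar z_j=g^j(\bar z_0)$ for $g(z)=z^2+1$. We have $w_j^2=w_{j+1}-\lambda z_j$. By descending induction, for $j<n$ the function $w_j/\sqrt{-\lambda}$ has absolute value $1$ at $y$, and its residue is a square root of $\bar z_j$.

As $0$ is not periodic for $g$, the polynomials $g^j$ are squarefree and pairwise coprime. So the residue field of $\cH(y)$ has degree at least $2^n\cdot 2^n$ over $k(\bar z_n,\bar w_n)$. This is the topological degree of $f^n$, so $y$ is the only point of $f^{-n}(\eta_2)$.

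By Lemma \ref{L:equi}, $\mu_f$ is a limit of Dirac masses, hence a Dirac mass. Its atom lies in $\{|z|=1,\ |w|=|\lambda|^{1/2}\}$, where $|4zw|=|\lambda|^{1/2}$. This gives the value of $\chi(f)$.

Note that $\htop(f)>0$. Indeed, above a fixed point $z_*$ of $g$ the map is $w\mapsto w^2+\lambda z_*$, which does not have potential good reduction and so has positive entropy \cite{FR}.
\end{example}

\begin{example}\label{E:wild}
Let $\operatorname{char}k=\ell>0$, and choose $\varpi\in K$ with $|\ell|<|\varpi|^{\ell-1}<1$. Give $X,U,V$ degree $1$ and $W$ degree $\ell$, and let
\[\mathcal S=\cO_K[X,U,V,W]/(X^\ell-U^{\ell-1}V-\varpi^\ell W).\]
Then $\Proj\mathcal S$ is a flat projective model of $\PP^2$ with integral special fibre. Define an endomorphism of $\mathcal S$ by
\begin{gather*}
\phi(U)=U^\ell,\qquad \phi(V)=V^\ell,\qquad \phi(X)=U^{\ell-1}V+\varpi W,\\
\phi(W)=\varpi^{-\ell}\big((U^{\ell-1}V+\varpi W)^\ell-(U^{\ell-1}V)^\ell\big).
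\end{gather*}
By the choice of $\varpi$, the element $\phi(W)$ lies in $\mathcal S$ and reduces to $W^\ell$. So $\phi$ is finite modulo the maximal ideal of $\cO_K$, and hence finite. It defines an endomorphism $f$ of $\PP^2$ of degree $\ell$ which extends to the model. The generic point of the special fibre gives a totally invariant divisorial point $p$, so $\mu_f=\delta_p$.

If $f$ had potential good reduction, $p$ would be the Gauss point in some linear coordinates. But at $p$ the residues of the ratios of linear forms lie in the function field of the curve $X^\ell=U^{\ell-1}V$. So (2) and (3) of Theorem \ref{T:main} hold, and (1) fails.
\end{example}

\begin{question}
Does Theorem \ref{T:main} hold whenever the residue characteristic does not divide $d$?
\end{question}

\end{document}
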